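\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{example}{Example}

\newcommand{\T}{{\mathrm{\scriptscriptstyle T}}}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\textsc{r}}
\newcommand{\lin}{\textsc{l}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\tM}{\tilde M}
\newcommand{\hyb}{\hat Y\langle b\rangle}
\newcommand{\hyg}{\hat Y\langle\gamma\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
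\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{\bf Rerandomization in multi-armed experiments\\ with many covariates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rerandomization with a tight balance threshold makes the difference in means about as precise as the fully interacted regression. With many covariates, a tight threshold accepts an exponentially small fraction of the allocations. The existing theory therefore stops at $o(\log N)$ covariates for $N$ units, and the standard implementation takes exponential time. We remove both barriers. For $Q$ arms of equal size and $J$ covariates with comparable leverage scores, we give a nonasymptotic, design-based theory of rerandomization using the Mahalanobis distance that reaches $QJ=o(N/\log^2N)$. First, for arbitrary potential outcomes, the covariance of the sample means interpolates, up to a factor $1+o(1)$, between its value under complete randomization and that of the oracle fully interacted regression. It approaches the latter as the threshold tightens. Second, the estimators satisfy a Berry--Esseen bound, and Wald-type intervals are valid. Third, an annealed pair-switching algorithm samples the design in polynomial time. The range of $QJ$ is optimal up to the logarithmic factor, even among all designs. The proofs rest on a new Poincar\'e inequality, which shows that a convex penalty on imbalance preserves the spectral gap of complete randomization. We assume no model for the outcomes or the covariates.
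\end{abstract}

\section{Introduction}

\subsection{Rerandomization with many covariates and many arms}

Consider an experiment with $N$ units, $Q$ arms and $J$ covariates. Among linear covariate adjustments, the fully interacted regression has the smallest asymptotic variance \citep{Lin13,ZD23}. It also has $Q(J+1)$ coefficients, and it is unstable unless this number is small relative to $N$. An alternative is to use the covariates in the design. Rerandomization using the Mahalanobis distance (ReM) draws an allocation uniformly from those whose covariate imbalance is below a threshold \citep{MR12,BDR16,LDR18,LDR20}. \citet{ZD23} showed that ReM with a small threshold brings even the unadjusted estimator close to the efficiency of the fully interacted regression. This matters most when $QJ$ is large, but their theory holds $Q$ and $J$ fixed. They left nonasymptotic results open and pointed to a shortage of suitable probability tools.

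The obstacle is the acceptance probability. Reducing the imbalance by a constant factor leaves a fraction of the allocations that is exponentially small in $QJ$. Existing analyses approximate the joint law of the outcome and covariate means by a normal law and divide the error by the acceptance probability. In this way \citet{WL22} proved, for two arms, that ReM attains the ideal precision with $J=o(\log N)$ covariates. To our knowledge this is the largest range established so far. Better normal approximations cannot extend it, because even the sharp bounds now available for independent sums \citep{Ling26,Zhilova26} have additive errors of order at least $N^{-1/2}$. Redrawing until acceptance becomes infeasible at the same point. It has thus been unclear whether tight rerandomization with many covariates is efficient, whether it retains enough randomness for inference, and whether it can be carried out. We answer all three questions affirmatively for arms of equal size.

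Our first contribution is a two-sided finite sample bound on the covariance of any linear estimator under ReM. It holds for all potential outcomes and involves the covariates only through their number and largest leverage score. When the leverage scores are comparable and $QJ=o(N/\log^2N)$, the sample means attain the covariance of the fully interacted regression with \emph{known} coefficients. They are also never worse than under complete randomization by more than a factor $1+o(1)$. No design can offer this efficiency in general when $QJ$ is proportional to $N$.

Our second contribution is inference in the same regime. We prove a Berry--Esseen bound for the exact randomization distribution under ReM, although the acceptance probability may be as small as $\exp(-N^{1-o(1)})$. We also give a conservative variance estimator.

Our third contribution is computational. We show that pair switching with annealing, followed by a rejection step, samples ReM in polynomial time up to a negligible error in total variation. Pair switching goes back at least to \citet{KAK19} and \citet{ZL23}, and \citet{LZZ26} combined a Metropolis chain with a rejection step to restore uniformity. What we add is a guarantee on running time and accuracy in nearly linear dimension.

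Other methods also accommodate many covariates. For two arms under complete randomization, the fully interacted regression has a bias that can matter once $J$ exceeds $N^{1/2}$ \citep{LD21}. Debiased versions attain the oracle variance for $J=o(N)$ \citep{LYW25}, and leave-one-out versions are exactly unbiased \citep{AGJJ25}. For two arms, the Gram--Schmidt walk design has finite sample variance bounds in any dimension and central limit theorems when $J$ grows as a small power of $N$ \citep{HSSZ24,CDG23}. These works change the estimator or the design. Our results concern the sample means and the original design of \citet{MR12}, and they allow the number of arms to grow.

\subsection{Notation and definitions}

Let $|\cdot|$ denote the Euclidean norm, $\|\cdot\|$ the operator norm, and $\|\cdot\|_p$ the $L^p$ norm of a random variable or vector. For symmetric matrices, $A\le B$ means that $B-A$ is positive semi-definite. Let $1(\cdot)$ be the indicator function, $\otimes$ the Kronecker product, $1_Q$ the vector of $Q$ ones, and $\Phi$ the standard normal distribution function. Write $x_+=\max(x,0)$.

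\section{Rerandomization in multi-armed experiments}

\subsection{Potential outcomes and linear estimators}

There are $Q\ge2$ arms and $N=nQ$ units. Unit $i$ has fixed potential outcomes $Y_i(1),\dots,Y_i(Q)$ and a fixed covariate vector $x_i\in\R^J$. The covariates are centered, and $S_x^2=(N-1)^{-1}\sum_ix_ix_i^\T$ is nonsingular. Let $\bar Y\in\R^Q$ collect the averages $\bar Y(q)=N^{-1}\sum_iY_i(q)$. The estimands are the contrasts $\tau=c^\T\bar Y$.

An allocation $Z=(Z_1,\dots,Z_N)$ assigns $n$ units to each arm, and we observe $Y_i=Y_i(Z_i)$. Complete randomization is the uniform law on all allocations. We mark it by the subscript $0$. Let $\hat Y(q)$ and $\hat x(q)$ be the sample means of the outcomes and covariates in arm $q$. For fixed $b=(b_1,\dots,b_Q)$ with $b_q\in\R^J$, define
\[
\hyb=\big(\hat Y(q)-b_q^\T\hat x(q)\big)_{q=1}^Q .
\]
The choice $b=0$ gives the sample means. Let $e_{b,i}(q)=Y_i(q)-\bar Y(q)-b_q^\T x_i$, and let $S_b$ be the matrix with entries $S_{b,qq'}=(N-1)^{-1}\sum_ie_{b,i}(q)e_{b,i}(q')$. Then
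\[
V_b=N\cov_0(\hyb)=Q\diag(S_{b,qq})_{q=1}^Q-S_b .
\]

Let $\gamma_q$ be the slope vector in the least squares fit of $Y_i(q)$ on $(1,x_i)$ over all $N$ units, and write $V_\lin=V_\gamma$. The oracle estimator $\hyg$ is uncorrelated with every $\hat x(q)$ under complete randomization, so $V_\lin\le V_b$ for all $b$. For fixed $Q$ and $J$, the matrix $V_\lin$ is the asymptotic covariance of the fully interacted regression \citep{ZD23}. It is our benchmark.

\subsection{Assignment mechanism}

Measure the imbalance of an allocation by
\[
M=n\sum_{q=1}^Q\hat x(q)^\T(S_x^2)^{-1}\hat x(q).
\]
This is the Mahalanobis distance of any $Q-1$ linearly independent contrasts of the $\hat x(q)$'s. Its mean under complete randomization is $d=(Q-1)J$.

\begin{definition}[ReM]
For a threshold $a>0$, ReM is the uniform law on the allocations with $M\le a$. We mark it by the subscript $\re$, and call $\nu=a/d$ the \emph{relative threshold}.
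\end{definition}

Our bounds depend on the covariates through
\[
\rho=n^{-1}\max_ix_i^\T(S_x^2)^{-1}x_i,\qquad \Delta=\rho^{1/2}\log N+d^{-1/2}.
\]
Up to a factor $1-1/N$, the number $\rho$ is $Q$ times the largest leverage score. Throughout, $\kappa\ge1$ is a sufficiently large absolute constant, which is fixed in the proofs.

\begin{condition}\label{cond}
$\nu\le1/2$ and $\varepsilon=\nu^{-\kappa}\Delta\le1/2$.
\end{condition}

\begin{example}\label{ex:lev}
The average of $x_i^\T(S_x^2)^{-1}x_i$ over the units is $(1-1/N)J$. If the maximum is of the same order, then $\rho$ is of order $QJ/N$. In this case $\Delta\to0$ if and only if $QJ\to\infty$ and $QJ=o(N/\log^2N)$. Condition~\ref{cond} then eventually holds, with $\varepsilon\to0$, for every fixed $\nu\le1/2$ and for every $\nu$ that tends to zero slowly enough.
\end{example}

The term $d^{-1/2}$ excludes bounded dimensions, where the limiting law is in general not normal and is already known \citep{LDR18,ZD23}.

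\section{Design-based theory of rerandomization}

\subsection{Efficiency and robustness}

Define
\[
V_{b,\nu}=(1-\nu)V_\lin+\nu V_b .
\]
Theorem~\ref{thm:cov} identifies it as the scaled covariance under ReM.

\begin{theorem}\label{thm:cov}
Assume Condition~\ref{cond}. Then some allocation satisfies $M\le a$. For all potential outcomes and all fixed $b$, we have $E_\re(\hyb)=\bar Y$ and
\[
(1-\varepsilon)V_{b,\nu}\ \le\ N\cov_\re(\hyb)\ \le\ (1+\varepsilon)V_{b,\nu}.
\]
\end{theorem}

There is no condition on the potential outcomes. They may be chosen adversarially, with knowledge of the covariates and the design. Since $V_{b,\nu}\le V_b$, the worst-case variance inflation relative to complete randomization is at most $1+\varepsilon$. Letting $\nu$ decrease gives the following immediate consequence.

\begin{corollary}\label{cor}
Suppose that $d\to\infty$ and $\rho\log^2N\to0$. Let $\nu\to0$ with $\nu\ge\Delta^{1/(2\kappa)}$. Then $\varepsilon\to0$ and, eventually, for all potential outcomes and all fixed $b$,
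\[
(1-\varepsilon)V_\lin\ \le\ N\cov_\re(\hyb)\ \le\ (1+\varepsilon)(V_\lin+\nu V_b).
\]
\end{corollary}

With $b=0$, the sample means are exactly unbiased and reach the oracle benchmark, up to a vanishing fraction of their unadjusted variance. No regression coefficient is estimated.

\subsection{Normal approximation and Wald-type inference}

Fix $b$ and $c$ with $c^\T V_bc>0$, and let $\hat\tau=c^\T\hyb$. Define
\[
\omega=\frac{\max_{i,q}|c_q|\max\{|e_{b,i}(q)|,|e_{\gamma,i}(q)|\}}{n\,(c^\T V_bc/N)^{1/2}} .
\]
The requirement $\omega\to0$ is the usual one that no unit dominates \citep{LD17}. Let $\hat s_{b,q}^2$ be the sample variance of $Y_i-b_q^\T x_i$ in arm $q$. Let $\hat s^2_{\lin,q}$ be the residual mean square from the least squares fit of $Y_i$ on $(1,x_i)$ in arm $q$. Put
\[
\hat v=n^{-1}\sum_qc_q^2\{(1-\nu)\hat s^2_{\lin,q}+\nu\hat s_{b,q}^2\},\qquad
\bar v=n^{-1}\sum_qc_q^2\{(1-\nu)S_{\gamma,qq}+\nu S_{b,qq}\}.
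\]
Then $\bar v\ge c^\T V_{b,\nu}c/N$, because $S_\gamma$ and $S_b$ are positive semi-definite.

\begin{theorem}\label{thm:clt}
Assume Condition~\ref{cond}.
\begin{enumerate}[(i)]
\item We have
\[
\sup_{t\in\R}\Big|\pr_\re\Big\{\frac{\hat\tau-\tau}{(c^\T V_{b,\nu}c/N)^{1/2}}\le t\Big\}-\Phi(t)\Big|\le\nu^{-\kappa}(\Delta+\omega)^{1/3}.
\]
\item If this bound tends to zero, then $\hat v/\bar v\to1$ in probability under ReM, and the interval $\hat\tau\pm\Phi^{-1}(1-\alpha/2)\hat v^{1/2}$ has asymptotic coverage at least $1-\alpha$.
\end{enumerate}
\end{theorem}

\begin{example}
In a $2^K$ factorial experiment, $Q=2^K$ and a standard factorial effect has $|c_q|=2/Q$ for all $q$. If the residuals are bounded and $c^\T V_bc$ is bounded away from zero, then $\omega$ is of order at most $N^{-1/2}$ whatever the value of $K$. For the covariates in Example~\ref{ex:lev}, Theorem~\ref{thm:clt} covers the range $2^KJ=o(N/\log^2N)$.
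\end{example}

\subsection{Sampling in polynomial time}

\begin{definition}[annealed pair switching]\label{def:alg}
Repeat the following trial until it returns an allocation.
\begin{enumerate}[(i)]
\item Draw $\beta$ uniformly from $[0,3/\nu]$, and draw $Z$ by complete randomization.
\item For $k=1,\dots,N$, perform $\lceil400N\log N\rceil$ steps of the following kind. Pick a pair of units uniformly, and let $M'$ be the imbalance after exchanging their arms. Make the exchange with probability $2^{-1}\min[1,\exp\{-k\beta(M'-M)/(2N)\}]$.
\item Return the current allocation with probability $\exp\{\beta(M-a)/2\}1(M\le a)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:alg}
Assume Condition~\ref{cond}.
\begin{enumerate}[(i)]
\item The acceptance probability satisfies
$\big|d^{-1}\log\pr_0(M\le a)+\{\log(1/\nu)-1+\nu\}/2\big|\le\varepsilon$.
\item The output of Definition~\ref{def:alg} is within total variation distance $N^{-10}$ of ReM. The expected number of steps is at most $\nu^{-\kappa}d^{3/2}N^2\log N$.
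\end{enumerate}
\end{theorem}

By part (i), redrawing until acceptance takes time exponential in $d$ once $\varepsilon$ is small. The bound in part (ii) is at most $d^2N^2\log N$ under Condition~\ref{cond}. After the covariates are standardized, each step takes a number of arithmetic operations proportional to $J$. Monte Carlo randomization tests under ReM therefore also take polynomial time.

\subsection{Sharpness of the dimension range}

Corollary~\ref{cor} assumes $\rho\log^2N\to0$. The condition $\rho\to0$ cannot be avoided, by ReM or by any other design.

\begin{proposition}\label{prop}
Let $J+1$ be a multiple of $Q$, let $k\ge0$ be an integer, and let $N=(J+1)(kQ+\lfloor Q/2\rfloor)$. There are covariates with equal leverage scores, so that $\rho=(1-1/N)QJ/N$, for which every allocation has $M\ge\rho d/9$. Moreover, fix any law on the allocations and any contrast $c$ without zero entries. There are potential outcomes with $V_\lin=0$ for which the mean squared error of $c^\T\hat Y\langle0\rangle$ is at least $\rho/9$ times its positive variance under complete randomization.
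\end{proposition}

\section{A Poincar\'e inequality for penalized randomization}\label{sec:tool}

We do not approximate the probability of the acceptance region. We replace the constraint by a penalty, study the penalized law through the dynamics of pair switching, and then return to the constraint.

Let $u_i=n^{-1/2}(S_x^2)^{-1/2}x_i$ and $T_q=\sum_{i:Z_i=q}u_i$, and stack the $T_q$'s into $T\in\R^{QJ}$. Then $M=|T|^2$ and $\rho=\max_i|u_i|^2$. At atypical allocations, one exchange can change $M$ by a large amount. We therefore modify $M$. For a large absolute constant $C_0$, put
\[
\theta=C_0\rho^{1/2}\log N,\qquad
\cK=\{t\in\R^{QJ}:|t_q^\T u_i|\le\theta\text{ for all }q,i\}.
\]

\begin{definition}[penalized randomization]
Let $\tM=M-E_G\{\dist(T+G,\cK)^2\}$, where the expectation is over a standard normal vector $G\in\R^{QJ}$. For $\beta\ge0$, the law $\pr_\beta$ gives each allocation a probability proportional to $\exp(-\beta\tM/2)$.
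\end{definition}

The modified imbalance $\tM$ is convex in $T$, has small increments everywhere, and almost equals $M$ at typical allocations. It is used only in the analysis. For a pair of units $\sigma=\{i,j\}$, let $Z^\sigma$ be $Z$ with the arms of $i$ and $j$ exchanged, and let $\nabla_\sigma f=f(Z^\sigma)-f(Z)$.

\begin{theorem}\label{thm:poincare}
Assume Condition~\ref{cond} and $0\le\beta\le3/\nu$. Every function $f$ of the allocation satisfies
\[
\var_\beta(f)\le\frac{1+\varepsilon}{2N}\sum_\sigma E_\beta\{(\nabla_\sigma f)^2\}.
\]
\end{theorem}

For complete randomization the sharp constant is $1/(2N)$ \citep{DS81}. The penalty leaves it essentially unchanged, although $\pr_\beta$ may concentrate on an exponentially small fraction of the allocations. This is a discrete analog of the inequality of \citet{BL76} for convex perturbations of a normal law. Spectral conditions for spin systems, such as that of \citet{EKZ22}, bound the operator norm of the interaction. Here that norm is of order $\beta$ and may diverge. We use instead that the interaction has a favorable sign and rows of small Euclidean norm.

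The proof follows the method of \citet{BE85}, in the discrete form of \citet{BCDP06}, with the reduction to triples of \citet{Caputo08}. To obtain the right dependence on $Q$, we add a Lyapunov function argument as in \citet{BBCG08}, based on the trace exponential of \citet{AW02}. We then deduce that the part of a linear statistic explained by $T$, its residual part, and $M-E_\beta(M)$ are approximate eigenfunctions of the dynamics. Stein's method gives normality. A discrete relative of the density formula of \citet{NV09} transfers the conclusions from $\pr_\beta$ to ReM.

\section{Discussion}

Rerandomization can replace the fully interacted regression in nearly the whole range of $QJ$ in which that regression can be fitted. The logarithmic limit on the number of covariates came from the method of proof and the method of sampling, and is not a property of the design.

Our results have several limitations. A gap of $\log^2N$ remains between Corollary~\ref{cor} and Proposition~\ref{prop}. We have not optimized $\kappa$ or the running time, so the bounds describe orders of magnitude and do not prescribe a threshold for a given sample size. The adjustment coefficients $b$ are fixed in advance. Finally, we use arms of equal size and balance all $Q-1$ contrasts. The resulting symmetry gives exact unbiasedness, which can fail for unequal sizes \citep{MR12}. The size of that bias with many covariates remains open.

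\newpage
\setcounter{section}{0}\setcounter{equation}{0}\setcounter{lemma}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thelemma}{S\arabic{lemma}}

\begin{center}\bf\Large Supplementary Material\end{center}

Section~\ref{s:facts} collects notation and elementary facts. Section~\ref{s:poincare} proves Theorem~\ref{thm:poincare}. Section~\ref{s:eigen} finds approximate eigenfunctions of the pair-switching dynamics. Section~\ref{s:transfer} passes from penalized randomization to ReM. Section~\ref{s:main} proves the remaining results of the paper.

\section{Notation and useful facts}\label{s:facts}

Assume Condition~\ref{cond} and $0\le\beta\le3/\nu$. Probabilities, expectations and norms without a subscript for the law refer to $\pr_\beta$. The letter $C$ denotes absolute constants. \emph{We write $O(x)$ for a quantity whose absolute value or norm is at most $\nu^{-C}x$.} Since $\nu\le1/2$, this notation absorbs absolute constants and powers of $\beta$. No constant depends on $\kappa$, which is chosen last. Hence each of the finitely many quantities $O(\Delta)$ below is at most $\varepsilon$, and is smaller than any prescribed absolute constant. In particular, this applies to $\theta$ and to $\eta=12\theta/\nu$.

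We have $\sum_iu_i=0$ and $\sum_iu_iu_i^\T=n^{-1}(N-1)I\le QI$. Taking traces gives $\rho\ge d/N$ and $\rho\ge J/(2n)$. It follows that $QJ\le N$, $N^{-1/2}\le\theta$ and $16\rho\le\theta$. The vector $T$ lies in the $d$-dimensional space $\cS=\{g\in\R^{QJ}:\sum_qg_q=0\}$. Its covariance under $\pr_0$ is the projection $\Pi=(I_Q-Q^{-1}1_Q1_Q^\T)\otimes I_J$ onto $\cS$. Define
\[
\delta_\sigma=\nabla_\sigma T\in\cS,\qquad B_q=\sum_{i:Z_i=q}u_iu_i^\T,\qquad\Lambda=\max_q\|B_q\|\in[1/2,Q],
\]
and let $D$ be the matrix with rows $\delta_\sigma^\T$.

\step{The penalty.} The function $\varphi(t)=\{|t|^2-\dist(t,\cK)^2\}/2=\max_{g\in\cK}(g^\T t-|g|^2/2)$ is convex and nonnegative. Its gradient is the projection onto $\cK$, so $0\le\nabla^2\varphi\le I$ almost everywhere. We have $\tM=2E_G\varphi(T+G)-QJ$, and $|g^\T\delta_\sigma|\le4\theta$ for $g\in\cK$. With $\psi=\beta\tM/2$, this gives
\begin{equation}\label{e:incr}
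-QJ\le\tM\le M,\qquad|\nabla_\sigma\tM|\le8\theta,\qquad|\nabla_\sigma\psi|\le\eta .
\end{equation}

\step{The dynamics.} Let $r_\sigma=\exp(-\nabla_\sigma\psi/2)\in[1-\eta,1+\eta]$, and put
\[
\cL f=\frac1N\sum_\sigma r_\sigma\nabla_\sigma f,\qquad
\Gamma(f,g)=\frac1{2N}\sum_\sigma r_\sigma\nabla_\sigma f\,\nabla_\sigma g,\qquad\Gamma(f)=\Gamma(f,f).
\]
Define $\cL_0$ and $\Gamma_0$ in the same way with $r_\sigma=1$. The weight $\pr_\beta(Z)r_\sigma(Z)$ is invariant under $Z\mapsto Z^\sigma$, whereas a product of three increments changes sign. Therefore
\begin{equation}\label{e:ibp}
-E(g\cL f)=E\Gamma(f,g),\qquad E\Gamma(f,gk)=E\{g\Gamma(f,k)\}+E\{k\Gamma(f,g)\}.
\end{equation}

\step{Linear statistics.} A \emph{linear statistic} has the form $L=\sum_i\ell_{i,Z_i}$. Centering the rows and columns of the array $(\ell_{iq})$ replaces $L$ by $L-E_0L$. For doubly centered arrays, the standard covariance formula for permutation statistics reads
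\begin{equation}\label{e:hoef}
\cov_0(L,L')=\frac n{N-1}\sum_{i,q}\ell_{iq}\ell'_{iq}.
\end{equation}
Direct summation gives $\cL_0L=-(L-E_0L)$, so $E_0\Gamma_0(L,L')=\cov_0(L,L')$. Both $\pr_\beta$ and $\pr_\re$ are invariant under relabeling the arms. Under each of them every $Z_i$ is uniform, and $L$ has mean $E_0L$.

\begin{lemma}\label{l:alg}
For every allocation:
\begin{enumerate}[(i)]
\item $|\delta_\sigma|^2\le8\rho$, $\sum_\sigma|\delta_\sigma|^2\le4Nd$, and $D^\T D\le12N\Lambda I$;
\item $\cL_0M+2(1-1/N)M$ equals a constant that does not depend on the allocation;
\item $\|D^\T D/(2N)-\Pi\|\le\max_q\|B_q-I\|+(M+1)/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma=\{i,j\}$, we have $g^\T\delta_\sigma=(g_{Z_i}-g_{Z_j})^\T(u_j-u_i)$ and $|\delta_\sigma|^2=2|u_i-u_j|^21(Z_i\ne Z_j)$. The first two bounds follow, using $\sum_{i<j}|u_i-u_j|^2=N\sum_i|u_i|^2\le NQJ$. Also
\[
|Dg|^2\le4\sum_{i,j}\{(g_{Z_i}^\T u_j)^2+(g_{Z_i}^\T u_i)^2\}\le4N(1+\Lambda)|g|^2 ,
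\]
which completes (i). Subtracting the pairs within arms gives $\sum_\sigma|\delta_\sigma|^2=2(N-n)\sum_i|u_i|^2+2M$. Part (ii) follows from $\nabla_\sigma M=2T^\T\delta_\sigma+|\delta_\sigma|^2$ and $\cL_0T=-T$.

For $g\in\cS$, the array $m_{ij}=g_{Z_j}^\T u_i$ has zero row and column sums. Expanding $|Dg|^2=\frac12\sum_{i,j}(m_{ij}+m_{ji}-m_{ii}-m_{jj})^2$ gives
\[
|Dg|^2=(N-1)|g|^2+N\sum_qg_q^\T B_qg_q+\sum_{q,q'}(g_{q'}^\T T_q)(g_q^\T T_{q'})+(g^\T T)^2 .
\]
Each of the last two terms is at most $M|g|^2$ in absolute value. This proves (iii).
\end{proof}

\begin{lemma}\label{l:pair}
Consider a law on the allocations whose probabilities change by a factor at most $e^{t}$ under each exchange, where $t\le1$. If $L,L'$ are linear with $\var_0L\le1$ and $\var_0L'\le1$, then the mean of $\Gamma_0(L,L')$ under this law differs from $\cov_0(L,L')$ by at most $Ct$.
\end{lemma}

\begin{proof}
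Give each arm $n$ seats, and seat its units uniformly at random. Transposing two seats is a bijection of the seatings that changes probabilities by a factor at most $e^t$. Any ordered pair of distinct seats is carried to any other by at most two transpositions. So the probabilities of $(Z_i,Z_j)$ are within a factor $e^{2t}$ of those under $\pr_0$. The product $\nabla_\sigma L\nabla_\sigma L'$ depends only on $(Z_i,Z_j)$ when $\sigma=\{i,j\}$. The difference of the means is thus at most $Ct\,(2N)^{-1}\sum_\sigma E_0|\nabla_\sigma L\nabla_\sigma L'|\le Ct$, by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of the Poincar\'e inequality}\label{s:poincare}

\subsection{A Lyapunov function}

\begin{lemma}\label{l:drift}
Let $\cL'=N^{-1}\sum_\sigma r'_\sigma\nabla_\sigma$ with rates $r'_\sigma\in[1-\eta,1+\eta]$, where the sum runs over all pairs or over all pairs disjoint from a given one. Let $\Psi_\lambda=\sum_q\tr\exp(\lambda B_q)$ with $|\lambda|\le\theta/\rho$. Then
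\[
\cL'\Psi_\lambda\le\sum_q\tr\big[e^{\lambda B_q}\{\lambda(I-B_q)+3\eta|\lambda|(I+B_q)\}\big].
\]
In particular, $-\cL'\Psi_1/\Psi_1\ge(\Lambda-\log N-3)/2$.
\end{lemma}

\begin{proof}
Fix $q$. An exchange that moves $i$ out of arm $q$ and $j$ into it adds $A=u_ju_j^\T-u_iu_i^\T$ to $B_q$. With $F=u_iu_i^\T+u_ju_j^\T$, we have $\|A\|\le\rho$, $-F\le A\le F$ and $A^2\le2\rho F$. Use the Golden--Thompson inequality $\tr e^{\lambda B_q+\lambda A}\le\tr(e^{\lambda B_q}e^{\lambda A})$ and the bound $e^{\lambda A}\le I+\lambda A+\lambda^2A^2$. Since $4|\lambda|\rho\le\eta$, they give
\[
r'_\sigma\nabla_\sigma\tr e^{\lambda B_q}\le\tr\{e^{\lambda B_q}(\lambda A+2\eta|\lambda|F)\}.
\]
Over all such exchanges, $\sum A=(N-1)I-NB_q$ and $\sum F\le N(I+B_q)$. Omitting at most $2N$ exchanges changes $\sum(\lambda A+2\eta|\lambda|F)$ by at most $6N|\lambda|\rho$ in norm. The first claim follows because $6\rho+1/N\le\eta$.

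For $\lambda=1$ and $3\eta\le1/2$, we get $-\cL'\Psi_1/\Psi_1\ge(\bar x-3)/2$. Here $\bar x$ is the average of the $QJ$ eigenvalues $x$ of the $B_q$'s with weights $e^x/\Psi_1$. The entropy of these weights is $\log\Psi_1-\bar x\le\log(QJ)$, so $\bar x\ge\Lambda-\log N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poincare}}

We show that
\begin{equation}\label{e:bochner}
E\{(\cL f)^2\}\ge\{1-O(\theta)\}E\Gamma(f)\quad\text{for all }f.
\end{equation}
The generator $\cL$ is reversible and irreducible. Applying \eqref{e:bochner} to its eigenfunctions shows that its spectral gap is at least $1-O(\theta)$. Hence
\begin{equation}\label{e:poincare}
\var(f)\le\{1+O(\theta)\}E\Gamma(f)\le2E\Gamma(f),
\end{equation}
and the theorem follows from $r_\sigma\le1+\eta$.

Put $y_\sigma=r_\sigma\nabla_\sigma f$ and $\mathcal E_\sigma=E\{r_\sigma(\nabla_\sigma f)^2\}/2$. Then $N^2E\{(\cL f)^2\}=\sum_{\sigma,\sigma'}E(y_\sigma y_{\sigma'})$ and $\sum_\sigma\mathcal E_\sigma=NE\Gamma(f)$. For disjoint $\sigma,\sigma'$, let $w=w_{\sigma\sigma'}=\nabla_\sigma\nabla_{\sigma'}\psi$. Split the double sum into
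\[
I_1=\sum_{\sigma\cap\sigma'\ne\emptyset}E(y_\sigma y_{\sigma'}),\quad
I_2=\sum_{\sigma\cap\sigma'=\emptyset}E(e^{-w/4}y_\sigma y_{\sigma'}),\quad
I_3=\sum_{\sigma\cap\sigma'=\emptyset}E\{(1-e^{-w/4})y_\sigma y_{\sigma'}\}.
\]

\step{Overlapping pairs.} Each pair lies in $N-2$ triples of units, and two distinct overlapping pairs lie in exactly one. Summing over triples $A$,
\[
I_1=\sum_AE\Big\{\Big(\sum_{\sigma\subset A}y_\sigma\Big)^2\Big\}-(N-3)\sum_\sigma E(y_\sigma^2).
\]
On each orbit of the permutations of $A$, the eigenvalues of $-\sum_{\sigma\subset A}\nabla_\sigma$ lie in $\{0,3,6\}$, and $0$ is simple. On that orbit $\pr_\beta$ varies by a factor at most $e^{2\eta}$, and $r_\sigma\ge1-\eta$. By comparison of Dirichlet forms, the reversible generator $\sum_{\sigma\subset A}r_\sigma\nabla_\sigma$ has gap at least $3(1-C\eta)$ there. The term for $A$ is therefore at least $3(1-C\eta)\sum_{\sigma\subset A}\mathcal E_\sigma$. Also $E(y_\sigma^2)\le2(1+\eta)\mathcal E_\sigma$. Since $3(N-2)-2(N-3)=N$,
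\begin{equation}\label{e:I1}
I_1\ge(1-C\eta)N^2E\Gamma(f).
\end{equation}

\step{The symmetric part of the disjoint pairs.} Fix $\sigma$. For $\sigma'$ disjoint from it, let
\[
r'_{\sigma'}=r_{\sigma'}e^{-w/4}=\{r_{\sigma'}(Z)r_{\sigma'}(Z^\sigma)\}^{1/2}\in[1-\eta,1+\eta].
\]
The weight $\pr_\beta(Z)r_\sigma r'_{\sigma'}$ is proportional to $\exp(-\bar\psi)$, where $\bar\psi$ is the average of $\psi$ over the four allocations $Z,Z^\sigma,Z^{\sigma'},Z^{\sigma\sigma'}$. It is thus the same at all four. The sum of $\nabla_\sigma f\nabla_{\sigma'}f$ over these four is $(\nabla_{\sigma'}\nabla_\sigma f)^2$. Hence
\[
I_2=\frac14\sum_{\sigma\cap\sigma'=\emptyset}E\{r_\sigma r'_{\sigma'}(\nabla_{\sigma'}\nabla_\sigma f)^2\}\ge0 .
\]
The generator $\cL'$ with rates $r'_{\sigma'}$ is reversible for the weights $\pr_\beta(Z)r_\sigma$. For any $g$, we have the elementary inequality $(\nabla_{\sigma'}g)^2\ge\nabla_{\sigma'}(g^2/\Psi_1)\nabla_{\sigma'}\Psi_1$. Summation by parts turns it into
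\[
\frac1{2N}\sum_{\sigma':\,\sigma'\cap\sigma=\emptyset}E\{r_\sigma r'_{\sigma'}(\nabla_{\sigma'}g)^2\}\ge E\{r_\sigma g^2(-\cL'\Psi_1/\Psi_1)\}.
\]
Take $g=\nabla_\sigma f$, sum over $\sigma$, and use Lemma~\ref{l:drift}. This gives
\begin{equation}\label{e:I2}
I_2\ge\tfrac12N^2E\{(\Lambda-\log N-3)\Gamma(f)\}.
\end{equation}

\step{The remainder and convexity.} Fix $Z$, and write $\delta=\delta_\sigma$ and $\delta'=\delta_{\sigma'}$. Let $H=\nabla^2\varphi(T+G)$ and $p_v=\exp(v^\T G-|v|^2/2)$. For disjoint pairs, $T(Z^{\sigma\sigma'})=T+\delta+\delta'$. Shifting the normal vector $G$ gives
\[
w=\beta\int_0^1\!\!\int_0^1e^{-st\,\delta^\T\delta'}E_G(p_{s\delta}\,p_{t\delta'}\,\delta^\T H\delta')\,ds\,dt .
\]
For all $\sigma,\sigma'$, disjoint or not, define $w^\circ_{\sigma\sigma'}$ by the same formula without the factor $e^{-st\,\delta^\T\delta'}$. The matrix $w^\circ$ is positive semi-definite, because $w^\circ_{\sigma\sigma'}=\beta E_G(v_\sigma^\T Hv_{\sigma'})$ with $v_\sigma=\delta_\sigma\int_0^1p_{s\delta_\sigma}ds$.

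Let $m=[E_G\{(\delta^\T H\delta')^2\}]^{1/2}\le8\rho$. Since $E_G(p_{s\delta}^2p_{t\delta'}^2)\le C$, we have $|w^\circ|\le C\beta m$. For disjoint pairs we also have $|w|\le C\beta m$ and $|w-w^\circ|\le C\beta m|\delta^\T\delta'|$. By Lemma~\ref{l:alg}(i), both $\sum_{\sigma'}m^2$ and $\sum_{\sigma'}(\delta^\T\delta')^2$ are at most $96N\Lambda\rho$. At most $2N$ pairs $\sigma'$ overlap $\sigma$. Consequently the symmetric matrix with entries
\[
(1-e^{-w/4})1(\sigma\cap\sigma'=\emptyset)-w^\circ/4
\]
has absolute row sums, and hence operator norm, $O(N\Lambda\rho)$. Since $w^\circ\ge0$ and $\sum_\sigma y_\sigma^2\le4N\Gamma(f)$, there is a number $\alpha=O(\rho)$ in $[0,1]$ with
\[
I_3\ge-\tfrac12\alpha N^2E\{\Lambda\Gamma(f)\}.
\]
By \eqref{e:I2} and $I_2\ge0$, we get $I_2+I_3\ge\alpha I_2+I_3\ge-O(\rho\log N)N^2E\Gamma(f)$. Together with \eqref{e:I1}, this proves \eqref{e:bochner}.\qed

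\subsection{Typical allocations}

Let $\cG$ be the set of allocations with $\max_{q,i}|T_q^\T u_i|\le\theta/4$ and $\max_q\|B_q-I\|\le24\eta$.

\begin{lemma}\label{l:good}
If $C_0$ is large enough, the following hold.
\begin{enumerate}[(i)]
\item $\|f-Ef\|_p\le2p\|\Gamma(f)^{1/2}\|_p$ for all $f$ and $p=2,4,8,\dots$.
\item $\pr_\beta(\cG^c)\le N^{-100}$.
\item $0\le M-\tM\le N^{-100}$ at all allocations within two exchanges of $\cG$.
\item On $\cG$, we have $|T_q|^2\le n\theta^2$, $|\nabla_\sigma M|\le3\theta$, and $D^\T D/(2N)=\Pi+O(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the argument of \citet{AS94}. Let $Ef=0$ and $p\ge4$. By reversibility, $E\Gamma(|f|^{p/2})\le(p^2/2)E\{|f|^{p-2}\Gamma(f)\}$. Applying \eqref{e:poincare} to $|f|^{p/2}$ and using H\"older's inequality gives $\|f\|_p^2\le\|f\|_{p/2}^2+p^2\|\Gamma(f)^{1/2}\|_p^2$. Iterate down to $p=2$.

(ii) Take $\lambda=\pm\theta/\rho$ in Lemma~\ref{l:drift}, and use $E\cL\Psi_\lambda=0$. With $y=\operatorname{sign}(\lambda)(x-1)$ for each eigenvalue $x$ of the $B_q$'s,
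\[
E\sum_ye^{|\lambda|y}\{y-3\eta(2+|y|)\}\le0 .
\]
There are at most $N$ terms. The expression in braces is at least $6\eta$ for $y\ge24\eta$, is nonnegative for $y\ge12\eta$, and is always at least $-3N$. Hence
\[
\pr_\beta\big(\max_q\|B_q-I\|>24\eta\big)\le N^3\exp(-12\eta\theta/\rho)\le\exp(-C_0^2\log^2N).
\]
Let $p$ be a power of two between $110\log N$ and $220\log N$. Since $\Lambda\le N$, the last bound gives $\|\Lambda^{1/2}\|_p\le3$ when $C_0\ge11$. The linear statistic $T_q^\T u_i$ has mean zero, and $\Gamma(T_q^\T u_i)\le12\Lambda\rho$ by Lemma~\ref{l:alg}(i). By (i) and Markov's inequality, $|T_q^\T u_i|\le C_1\rho^{1/2}\log N$ with probability at least $1-e^{-p}$, where $C_1$ does not depend on $C_0$. Take $C_0\ge4C_1$ and use a union bound.

(iii) Such an allocation has $\max_{q,i}|T_q^\T u_i|\le\theta/4+4\rho\le\theta/2$. Thus
\[
M-\tM\le E_G\{|G|^21(T+G\notin\cK)\}\le2N\big[2N^2\exp\{-\theta^2/(8\rho)\}\big]^{1/2}\le N^{-100}.
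\]

(iv) We have $|T_q|^2\le2T_q^\T B_qT_q=2\sum_{i:Z_i=q}(T_q^\T u_i)^2\le n\theta^2$ and $|\nabla_\sigma M|\le2\theta+8\rho$. So $M\le N\theta^2$, and Lemma~\ref{l:alg}(iii) gives the last claim.
\end{proof}

Every function whose moments we take in Sections~\ref{s:eigen} and~\ref{s:transfer} is bounded by $O(N^{10})$. The set $\cG^c$ therefore contributes $O(N^{-10})$ to its $L^p$ norms for $p\le4$. We absorb these contributions, and the errors from Lemma~\ref{l:good}(iii), into the stated error terms.

\section{Approximate eigenfunctions}\label{s:eigen}

For a family $y=(y_\sigma)$ of functions of $Z$, let $\|y\|_*^2=(2N)^{-1}\sum_\sigma E|y_\sigma|^2$. By \eqref{e:poincare}, $\|f-Ef\|_2\le2\|\nabla f\|_*$, also for vector-valued $f$. Define
\[
R_\sigma f=N^{-1}\sum_{\sigma':\,\sigma'\cap\sigma\ne\emptyset}\{|\nabla_{\sigma'}f(Z)|+|\nabla_{\sigma'}f(Z^\sigma)|\}.
\]
The sum has at most $2N$ terms. The Cauchy--Schwarz inequality and the change of variables $Z\mapsto Z^\sigma$ give
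\begin{equation}\label{e:overlap}
\|Rf\|_*\le C\|\nabla f\|_* .
\end{equation}

\begin{lemma}\label{l:gamma}
Let $L$ be linear with $\var_0L\le1$. Let $U$ be a scalar or vector linear statistic with $\cov_0U\le I$ and $|\nabla_\sigma U|\le\bar\omega$ everywhere. Then $\|\nabla L\|_*\le C$ and
\[
\|\Gamma_0(U,L)-\cov_0(U,L)\|_2\le C(\bar\omega+\eta).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{l:pair} gives the first claim. Applied to $g^\T U$ for unit vectors $g$, it also gives $|E\Gamma_0(U,L)-\cov_0(U,L)|\le C\eta$. An exchange $\sigma$ affects only the terms of $\Gamma_0(U,L)$ whose pairs overlap $\sigma$, so $|\nabla_\sigma\Gamma_0(U,L)|\le\bar\omega R_\sigma L$. Apply \eqref{e:poincare} and \eqref{e:overlap}.
\end{proof}

\begin{lemma}\label{l:eigen}
Let $L$ be linear with $E_0L=0$ and $\var_0L\le1$, and let $\xi=\cov_0(T,L)$. Then
\begin{enumerate}[(i)]
\item $\|\cL L+L+\beta\xi^\T T\|_2=O(\theta)$;
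\item $(1+\beta)EM=d\{1+O(\theta)\}$;
\item $\|\cL M+2(1+\beta)(M-EM)\|_2=O(\theta d^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f\in\{L,M\}$, we compute the increments of $(\cL-\cL_0)f=N^{-1}\sum_{\sigma'}(r_{\sigma'}-1)\nabla_{\sigma'}f$. The pairs $\sigma'$ that overlap $\sigma$ contribute at most $\eta R_\sigma f$ to $\nabla_\sigma(\cL-\cL_0)f$. For disjoint pairs,
\[
\nabla_\sigma\{(r_{\sigma'}-1)\nabla_{\sigma'}f\}=r_{\sigma'}(e^{-w/2}-1)\nabla_{\sigma'}f+(r_{\sigma'}e^{-w/2}-1)\nabla_\sigma\nabla_{\sigma'}f .
\]
On $\cG$, Lemma~\ref{l:good}(iii) gives $w=\beta\delta_\sigma^\T\delta_{\sigma'}+O(N^{-100})$. There the matrix with entries $N^{-1}r_{\sigma'}(e^{-w/2}-1)1(\sigma\cap\sigma'=\emptyset)$ equals $-\beta DD^\T/(2N)+O(\theta)$ in operator norm. Indeed, the terms of order $w^2$ and the overlapping pairs have absolute row and column sums $O(\rho)$, and replacing $r_{\sigma'}$ by one costs at most $\beta\eta\|D\|^2/N=O(\theta)$. Since $D^\T\nabla f/(2N)=\Gamma_0(T,f)$, we obtain
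\begin{equation}\label{e:commute}
\|\nabla(\cL-\cL_0)f+\beta D\Gamma_0(T,f)-Sf\|_*=O(\theta)(1+\|\nabla f\|_*),
\end{equation}
where $S_\sigma f=N^{-1}\sum_{\sigma':\,\sigma'\cap\sigma=\emptyset}(r_{\sigma'}e^{-w/2}-1)\nabla_\sigma\nabla_{\sigma'}f$.

(i) We have $SL=0$ and $\cL_0L=-L$. Lemma~\ref{l:gamma} gives $\|\Gamma_0(T,L)-\xi\|_2=O(\theta)$, and $D\xi=\nabla(\xi^\T T)$. So \eqref{e:commute} yields $\|\nabla(\cL L+L+\beta\xi^\T T)\|_*=O(\theta)$. The function in parentheses has mean zero, and \eqref{e:poincare} proves (i).

(ii) Apply (i) to the coordinates $T^{(1)},\dots,T^{(d)}$ of $T$ in an orthonormal basis of $\cS$. This gives
\begin{equation}\label{e:LT}
\|\cL T+(1+\beta)T\|_2=O(\theta d^{1/2}).
\end{equation}
By Lemma~\ref{l:pair}, $E\Gamma(T^{(k)})=1+O(\theta)$. Hence $EM\le Cd$ by \eqref{e:poincare}, and $-E(T^\T\cL T)=d\{1+O(\theta)\}$ by \eqref{e:ibp}. Now (ii) follows from \eqref{e:LT}.

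(iii) Lemma~\ref{l:alg}(i) gives, for every allocation,
\begin{equation}\label{e:gradM}
(2N)^{-1}|\nabla M-2DT|^2=(2N)^{-1}\sum_\sigma|\delta_\sigma|^4\le16\rho d .
\end{equation}
With Lemma~\ref{l:good}(iv), this yields $\|\nabla M\|_*=O(d^{1/2})$ and $\|\Gamma_0(T,M)-2T\|_2=O(\theta d^{1/2})$. For disjoint pairs, $\nabla_\sigma\nabla_{\sigma'}M=2\delta_\sigma^\T\delta_{\sigma'}$. On $\cG$, dropping the factor $e^{-w/2}$ from $S_\sigma M$ costs $O(|\delta_\sigma|^2)$, and adding the overlapping pairs costs $O(\rho^{1/2}|\delta_\sigma|)$. Thus
\[
S_\sigma M=2\delta_\sigma^\T(\cL-\cL_0)T+O(\rho^{1/2}|\delta_\sigma|).
\]
By \eqref{e:LT} and $\|\delta\|_*^2\le2d$, we get $\|SM+2\beta DT\|_*=O(\theta d^{1/2})$. Then \eqref{e:commute} and \eqref{e:gradM} give $\|\nabla(\cL-\cL_0)M+2\beta\nabla M\|_*=O(\theta d^{1/2})$. Lemma~\ref{l:alg}(ii) and \eqref{e:poincare} complete the proof.
\end{proof}

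\section{From penalized randomization to ReM}\label{s:transfer}

By Lemma~\ref{l:eigen}(ii), $E_\beta M>a$ at $\beta=1/2$ and $E_\beta M<a$ at $\beta=2/\nu$. By continuity, some $\beta_*$ between them has $E_{\beta_*}M=a$. In this section $\beta=\beta_*$. Then $(1+\beta)\nu=1+O(\theta)$, and in particular $\beta a\ge d/4$. Put
\[
X=(M-a)/d^{1/2},\qquad s=\beta d^{1/2}/2,\qquad W=sX,\qquad h(t)=e^t1(t\le0).
\]
On $\cG$, Lemma~\ref{l:good}(iv) and \eqref{e:gradM} give
\begin{equation}\label{e:GX}
|\nabla_\sigma W|\le\eta,\qquad\Gamma(X)=4M/d+O(\theta)(1+M/d).
\end{equation}
Hence $E\Gamma(X)=4\nu+O(\theta)$ and $\|X\|_2=O(1)$. It follows that $\|\Gamma(X)\|_2=O(1)$ and $\|T\|_4=O(d^{1/2})$, and then $\|X\|_4=O(1)$ by Lemma~\ref{l:good}(i). Lemma~\ref{l:eigen}(iii) and \eqref{e:ibp} give $2(1+\beta)E(X^2)=4\nu+O(\theta)$, so $E(X^2)\ge\nu^2$. Since $EX=0$, H\"older's inequality gives $2EX_+=E|X|\ge\|X\|_2^3/\|X\|_4^2$. Therefore
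\begin{equation}\label{e:Xplus}
1/EX_+=O(1).
\end{equation}

Call a function $F$ \emph{regular} if $\max|F|=O(N^3)$ and $\|F\|_2+\|\nabla F\|_*=O(1)$. Lemma~\ref{l:transfer} replaces the hard constraint by the Lipschitz weight $X_+$.

\begin{lemma}\label{l:transfer}
Let $F$ be regular.
\begin{enumerate}[(i)]
\item If $A\subset[-\beta a/4,\eta]$ is an interval of length $l\ge\eta$, then $E\{|F|1(\cG)1(W\in A)\}=O(l/s)$.
\item $1/Eh(W)=O(d^{1/2})$. In particular, some allocation has $M\le a$.
\item $E_\re F=E(FX_+)/EX_++O(\Delta+E|\Gamma(X,F)|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $k:\R\to[0,1]$, the identities \eqref{e:ibp} give
\begin{equation}\label{e:flux}
E\{F\,\Gamma(X,k(W))\}=-E\{Fk(W)\cL X\}-E\{k(W)\Gamma(X,F)\}.
\end{equation}
The right side is $O(1)$, because $\|\cL X\|_2=O(1)$ by Lemma~\ref{l:eigen}(iii).

(i) Let $k$ rise linearly from $0$ to $1$ across the $\eta$-neighborhood of $A$ and be constant on either side. Then $\Gamma(X,k(W))\ge0$ everywhere. On $\cG\cap\{W\in A\}$, we have $a/2\le M\le2a$, so \eqref{e:GX} gives $\Gamma(X,k(W))=s\Gamma(X)/(l+2\eta)\ge s\nu/(3l)$. Apply \eqref{e:flux} to the regular function $|F|$.

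(ii) and (iii) Take $k(t)=\min(e^t,1)$, whose derivative is $h$. By \eqref{e:GX}, on $\cG$,
\[
\Gamma(X,k(W))=4\nu s\,h(W)+O(s)\big\{(\theta+|W|/d)h(W)+1(|W|\le\eta)\big\}.
\]
Multiply the error term by $|F|$ and take expectations. Apply (i) to $[-\eta,\eta]$ and to a partition of $[-\beta a/4,0]$ into intervals of lengths between one and two. For $W<-\beta a/4$, use $h(W)\le e^{-d/16}$ and $|W|=O(d)$. The total is $O(\Delta)$. On the right side of \eqref{e:flux}, use Lemma~\ref{l:eigen}(iii) and $|Xk(sX)-X_+|\le1/s$. We obtain
\begin{equation}\label{e:transfer}
4\nu s\,E\{Fh(W)\}=2(1+\beta)E(FX_+)+O(\Delta+E|\Gamma(X,F)|).
\end{equation}
Taking $F=1$ and using \eqref{e:Xplus} proves (ii). The density of $\pr_\re$ with respect to $\pr_\beta$ is proportional to $\exp\{\beta(\tM-a)/2\}1(M\le a)$. This function lies in $[0,1]$, and it equals $h(W)+O(N^{-100})$ on $\cG$. So $E_\re F=E\{Fh(W)\}/Eh(W)+O(N^{-10})$. Dividing \eqref{e:transfer} by its version with $F=1$ proves (iii).
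\end{proof}

For a linear statistic $L$, define
\[
v(L)=\var_0L-(1-\nu)|\cov_0(T,L)|^2\ \in\ [\nu\var_0L,\ \var_0L].
\]

\begin{lemma}\label{l:linear}
Let $L$ be linear with $E_0L=0$, $\var_0L=1$ and $|\nabla_\sigma L|\le\bar\omega\le4$ everywhere. Write $v=v(L)$, and let $\zeta$ be normal with mean zero and variance $v$. Then
\begin{enumerate}[(i)]
\item $E_\re(L^2)=v+O(\Delta)$;
\item $E_\re\chi(L)=E\chi(\zeta)+O(\Delta+\bar\omega)$ whenever $\chi$, $\chi'$ and $\chi''$ are bounded by one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=\cov_0(T,L)$ and $L^\circ=L-(1-\nu)\xi^\T T$. Then $\var_0L^\circ\le1$ and $\cov_0(L^\circ,L)=v$. Apply Lemma~\ref{l:eigen}(i) to $L$ and to $\xi^\T T$, and use $(1+\beta)\nu=1+O(\theta)$. This gives
\begin{equation}\label{e:poisson}
\|\cL L^\circ+L\|_2=O(\theta).
\end{equation}
Lemma~\ref{l:gamma} gives $\|\Gamma(L)\|_2\le C$ and $E\Gamma(L^\circ)\le C$. Hence $\|L\|_4\le C$, the function $L^2$ is regular, and $\Xi=\{\Gamma(L^\circ)\Gamma(L)\}^{1/2}$ satisfies $\|\Xi\|_{4/3}\le C$.

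\step{Near orthogonality to the imbalance.} Let $L'\in\{L,L^\circ\}$ and $\xi'=\cov_0(T,L')$. By \eqref{e:gradM},
\[
\Gamma(X,L')=2d^{-1/2}T^\T\xi'+2d^{-1/2}T^\T\{\Gamma_0(T,L')-\xi'\}+O(\theta)\{1+\Gamma(X)^{1/2}\}\Gamma(L')^{1/2}.
\]
We have $\|T^\T\xi'\|_2\le C$ by \eqref{e:poincare}. H\"older's inequality and Lemma~\ref{l:gamma} now give
\begin{equation}\label{e:orth}
\|\Gamma(X,L')\|_{4/3}=O(\Delta).
\end{equation}
Let $\chi$ be as in (ii), or let $\chi(t)=t^2$. On $\cG$, Taylor's formula and $|\nabla_\sigma X|\le3\theta$ give $\Gamma(X,\chi(L))=\chi'(L)\Gamma(X,L)+O(\theta)\Gamma(L)$. By \eqref{e:orth} and Lemma~\ref{l:transfer}(iii),
\begin{equation}\label{e:reduce}
E_\re\chi(L)=E\{\chi(L)X_+\}/EX_++O(\Delta).
\end{equation}

\step{A weighted Stein identity.} Let $f(t)=t$, or let $f$, $f'$ and $f''$ be $O(1)$. By \eqref{e:poisson} and \eqref{e:ibp},
\[
E\{Lf(L)X_+\}=E\{X_+\Gamma(L^\circ,f(L))\}+E\{f(L)\Gamma(L^\circ,X_+)\}+O(\theta).
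\]
Consider the second term on the right. On $\cG\cap\{|W|>\eta\}$, no exchange changes the sign of $X$, so $\Gamma(L^\circ,X_+)=1(X>0)\Gamma(L^\circ,X)$. This part contributes $O(\Delta)$ by \eqref{e:orth}. On $\cG\cap\{|W|\le\eta\}$, we have $\Gamma(L^\circ,X_+)=O(1)\Gamma(L^\circ)^{1/2}$. By the Cauchy--Schwarz inequality and Lemma~\ref{l:transfer}(i) with $F=f(L)^2$, this part contributes $O\{(\eta/s)^{1/2}\}=O(\Delta)$. Thus
\begin{equation}\label{e:stein}
E\{Lf(L)X_+\}=E\{X_+\Gamma(L^\circ,f(L))\}+O(\Delta).
\end{equation}

\step{Proof of (i).} With $f(t)=t$, \eqref{e:stein} gives $E(L^2X_+)=E\{X_+\Gamma_0(L^\circ,L)\}+O(\Delta)$. Let $g=d^{-1/2}\{1+(\tM-a)_+\}$, which equals $X_++O(d^{-1/2})$ on $\cG$. By \eqref{e:incr}, an exchange changes $g(Z)\pr_\beta(Z)$ by a factor at most $e^{\eta+8\theta}$. Lemma~\ref{l:pair} gives $E\{g\Gamma_0(L^\circ,L)\}=\{v+O(\theta)\}Eg$. Hence $E(L^2X_+)=vEX_++O(\Delta)$, and (i) follows from \eqref{e:reduce} and \eqref{e:Xplus}.

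\step{Proof of (ii).} For a standard normal target and a $1$-Lipschitz test function, the solution of Stein's equation and its first two derivatives are bounded by $2$ \citep[Lemma~2.4]{CGS11}. Since $\nu\le v\le1$, rescaling gives a solution of $vf'(t)-tf(t)=\chi(t)-E\chi(\zeta)$ with $f,f',f''=O(1)$. By Taylor's formula,
\[
\Gamma(L^\circ,f(L))=f'(L)\Gamma_0(L^\circ,L)+O(\bar\omega+\theta)\Xi .
\]
Lemma~\ref{l:gamma} with $U=L$ gives $\|\Gamma_0(L^\circ,L)-v\|_2=O(\bar\omega+\theta)$. So \eqref{e:stein} implies $E[\{\chi(L)-E\chi(\zeta)\}X_+]=O(\Delta+\bar\omega)$, and (ii) follows from \eqref{e:reduce} and \eqref{e:Xplus}.
\end{proof}

\section{Proofs of the results on rerandomization}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
Lemma~\ref{l:transfer}(ii) shows that ReM is well defined, and unbiasedness follows from symmetry. We claim that every linear statistic satisfies
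\begin{equation}\label{e:all}
\var_\re L=v(L)+O(\Delta)\var_0L .
\end{equation}
Let its array be doubly centered, with columns $\ell_1,\dots,\ell_Q\in\R^N$. By symmetry, $\pr_\re(Z_i=q,Z_j=q')=\alpha_{ij}+K_{ij}1(q=q')$ for some numbers $\alpha_{ij}$ and $K_{ij}$. Hence $\var_\re L=\sum_q\ell_q^\T K\ell_q$. By \eqref{e:hoef},
\[
\var_0L=\frac n{N-1}\sum_q|\ell_q|^2,\qquad\cov_0(T_q,L)=\frac n{N-1}\sum_i\ell_{iq}u_i .
\]
So each of $\var_\re L$, $v(L)$ and $\var_0L$ is a sum over $q$ of one quadratic form, the same for all $q$, evaluated at $\ell_q$. It therefore suffices to prove \eqref{e:all} for arrays $\ell_{iq}=y_it_q$, where $y$ is any centered unit vector and $t$ is a single nonzero centered vector of our choice. Take $t=(1,-1,1,-1,\dots)$, with last entry zero if $Q$ is odd. Then $\var_0L\ge2/3$ and $|\nabla_\sigma L|\le3$. Lemma~\ref{l:linear}(i) applies to $L/(\var_0L)^{1/2}$ and proves \eqref{e:all}.

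Since $\var_0L\le v(L)/\nu$, we get $\var_\re L=\{1+O(\Delta)\}v(L)$. Now let $L=c^\T\hyb$ for any $c\in\R^Q$. The difference $L-c^\T\hyg$ is a linear function of $T$, and $c^\T\hyg$ is uncorrelated with $T$ under $\pr_0$. Therefore $|\cov_0(T,L)|^2=c^\T(V_b-V_\lin)c/N$, and $v(L)=c^\T V_{b,\nu}c/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
(i) We may assume that $\Delta+\omega\le1$. Let $v_0=c^\T V_bc/N$. The statistic $L=(\hat\tau-\tau)/v_0^{1/2}$ has increments at most $4\omega$. Approximate the indicator of a half-line from above and below by smooth functions that vary on an interval of length $l\le1$. By Lemma~\ref{l:linear}(ii), the Kolmogorov distance is $O\{l+(\Delta+\omega)/l^2\}$. Take $l=(\Delta+\omega)^{1/3}$.

(ii) By \eqref{e:all} and \eqref{e:hoef}, every linear statistic, centered or not, satisfies
\begin{equation}\label{e:crude}
\var_\re L\le4Q^{-1}\sum_{i,q}\ell_{iq}^2 .
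\end{equation}
For $*\in\{b,\gamma\}$, let $A_*=n^{-2}\sum_ic_{Z_i}^2e_{*,i}(Z_i)^2$. Its mean is $\bar A_*=(1-1/N)n^{-1}\sum_qc_q^2S_{*,qq}$. Both $\bar A_*$ and $v_0$ are at most $\bar v/\nu$. The entries of the array of $A_*$ lie in $[0,\omega^2v_0]$, so \eqref{e:crude} gives $\var_\re A_*\le4\omega^2v_0\bar A_*\le4(\omega\bar v/\nu)^2$. Thus $(A_*-\bar A_*)/\bar v\to0$ in probability.

It remains to account for fitting within arms. Let $\tilde u_i=(n^{-1/2},u_i^\T)^\T$, so that $|\tilde u_i|^2\le3\rho$. On $\cG$, the matrix $\sum_{i:Z_i=q}\tilde u_i\tilde u_i^\T$ is at least $I/2$, by Lemma~\ref{l:good}(iv). The residual sum of squares in arm $q$ then falls short of $\sum_{i:Z_i=q}e_{\gamma,i}(q)^2$ by at most $2|m_q|^2$, where $m_q=\sum_{i:Z_i=q}\tilde u_ie_{\gamma,i}(q)$. The vector $m_q$ has mean zero, and \eqref{e:crude} gives $E_\re|m_q|^2\le C\rho nS_{\gamma,qq}$. The same argument with only the intercept handles $\hat s^2_{b,q}$. On $\cG$, the total effect on $\hat v$ has mean at most $C\rho\bar v$. The divisors $n-J-1$ and $n-1$ differ from $n$ by a relative error at most $4\rho$. Finally, the density of $\pr_\re$ with respect to $\pr_{\beta_*}$ is $O(d^{1/2})$ by the proof of Lemma~\ref{l:transfer}, so $\pr_\re(\cG^c)\to0$. Hence $\hat v/\bar v\to1$ in probability. Coverage follows from (i) and $\bar v\ge c^\T V_{b,\nu}c/N$.
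\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For $0\le\beta\le3/\nu$, let
\begin{equation}\label{e:p}
p(\beta)=E_\beta\big[e^{\beta(\tM-a)/2}1(M\le a)\big]=\frac{\pr_0(M\le a)}{E_0\exp\{-\beta(\tM-a)/2\}} .
\end{equation}
Lemmas~\ref{l:good} and~\ref{l:transfer}(ii) give $1\le1/p(\beta_*)=O(d^{1/2})$.

(i) By \eqref{e:p} and Lemma~\ref{l:eigen}(ii),
\[
\log\pr_0(M\le a)=\log p(\beta_*)-\frac12\int_0^{\beta_*}(E_\beta\tM-a)\,d\beta=-\frac d2\{\log(1+\beta_*)-\nu\beta_*\}+O(d\Delta).
\]
Now use $(1+\beta_*)\nu=1+O(\theta)$.

(ii) Fix $\beta$, and first run step (ii) of Definition~\ref{def:alg} with $\tM$ in place of $M$. Stage $k$ is then a lazy chain that is reversible for $\mu_k=\pr_{k\beta/N}$. Its spectral gap is at least $1/(4N)$, by Theorem~\ref{thm:poincare} and \eqref{e:incr}. Any two allocations are at most $N$ exchanges apart, so \eqref{e:incr} also gives $\mu_{k-1}\le e\mu_k$.

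Suppose that the law at the start of stage $k$ has a density of $L^2$ norm at most $2$ with respect to $\mu_{k-1}$. This holds for $k=1$. Its density with respect to $\mu_k$ then has $L^2$ norm at most $4$ throughout the stage, and is within $4N^{-100}$ of one in $L^2$ at the end. By induction this holds for all $k$. In particular, at each step the chain lies outside $\cG$ with probability at most $4N^{-50}$. On $\cG$, the transition probabilities based on $M$ and $\tM$ differ by $O(N^{-100})$ in total. There are at most $N^4$ steps. Coupling the two chains shows that the actual algorithm ends step (ii) within total variation distance $N^{-40}$ of $\pr_\beta$.

The measure with weights $\pr_\beta(Z)e^{\beta(\tM-a)/2}1(M\le a)$ equals $p(\beta)\pr_\re$. By Lemma~\ref{l:good}, the sub-probability law of the output of one trial is therefore within $N^{-30}$ of $\bar p\,\pr_\re$, where $\bar p$ is the average of $p(\beta)$ over $[0,3/\nu]$. Since $\tM-a\ge-3d$, formula \eqref{e:p} gives $p(\beta)\ge e^{-2}p(\beta_*)$ for $\beta_*\le\beta\le\beta_*+1/d$. Hence $1/\bar p=O(d^{3/2})\le N^2$. The output is within $N^{-10}$ of $\pr_\re$, and the expected number of trials is $O(d^{3/2})$. Each trial has at most $CN^2\log N$ steps.
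\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Divide the units into $J+1$ strata of size $m=kQ+\lfloor Q/2\rfloor$, and let the covariates be $J$ of the centered stratum indicators. All leverage scores equal $1/m-1/N$, so $\rho\le(N-1)/(nm)$. Let $n_{qj}$ count the units of stratum $j$ in arm $q$. The distance from $m/Q$ to the nearest integer is at least $1/3$. Therefore
\[
M=\frac{N-1}{nm}\sum_{q=1}^Q\sum_{j=1}^{J+1}(n_{qj}-m/Q)^2\ge\rho d/9 .
\]
Under any law on the allocations, some unit vector $g\in\cS$ thus has $E\{(g^\T T)^2\}\ge\rho/9$, whereas $\var_0(g^\T T)=1$. Take $Y_i(q)=ng_q^\T u_i/c_q$. These potential outcomes are linear in $x_i$, so $V_\lin=0$. Moreover, $\tau=0$ and $c^\T\hat Y\langle0\rangle=g^\T T$.
\end{proof}

\end{document}
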